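\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem*{theorem}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\D}{\mathbb{D}}

\begin{document}

\title[]{Simply connected domains capturing few Neumann eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shape optimization, limit shapes, Riesz means, P\'olya's conjecture.}
\subjclass[2020]{35P15, 35P20, 49Q10 (primary) and 30C35, 47B35 (secondary)}

\begin{abstract}
Among all simply connected planar domains of area $1$, which one has the fewest
Neumann eigenvalues below a large threshold? We show that the answer is
asymptotically the disk when the eigenvalues are counted by a Riesz mean of any
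order $\gamma>0$. The disk is optimal up to and including the second term of
Weyl's law, and all almost optimal domains converge to it. No convexity or
boundary regularity is assumed. The reason is that, after averaging in the
energy, no boundary microstructure produces fewer eigenvalues than a straight
wall. This follows from a version of P\'olya's inequality with an explicit gain,
which we prove using the index of a matrix Toeplitz operator.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}
Antunes \& Freitas \cite{AF} discovered that the rectangle of area $1$ minimizing
the $k$-th Dirichlet eigenvalue tends to the square as $k\to\infty$. The Neumann
counterpart is due to van den Berg, Bucur \& Gittins \cite{BBG}. Both are
statements about lattice points in ellipses. The leading term of the count sees
only the area, the next term sees the perimeter, and so the optimal shape should
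solve an isoperimetric problem. This reasoning can fail, because the shape is
allowed to depend on the frequency. For lattice points in triangles, Marshall \&
Steinerberger \cite{MS} found infinitely many limit shapes.

The question behind these examples is what happens when the shape is free.
Formally, let $0=\mu_1\le\mu_2\le\dots$ be the Neumann eigenvalues of a domain
$\Omega\subset\mathbb{R}^2$ of finite area. We define them by the min-max
principle on $H^1(\Omega)$, so that no regularity is needed. Let
$$
N_\Omega(\mu)=\#\{j:\mu_j<\mu\}
\qquad\text{and}\qquad
R_\gamma(\Omega,\lambda)=\sum_j(\lambda-\mu_j)_+^\gamma .
$$
The Riesz mean $R_\gamma$ approaches the counting function as $\gamma\to0$.
Extending work of Larson \cite{L}, Frank \& Larson found the limit shape among
convex sets.

\begin{theorem}[Frank \& Larson, \cite{FLconvex,FLsurvey}]
Let $\gamma>0$. The minimizers of $R_\gamma(\,\cdot\,,\lambda)$ among convex
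planar domains of area $1$ converge, up to translations, to a disk as
$\lambda\to\infty$.
\end{theorem}

\subsection{Domains capturing eigenvalues}
Frank \& Larson \cite{FLsurvey} ask whether optimizers converge to a ball
without a restriction such as convexity. Already at leading order, this is tied
to P\'olya's conjecture \cite{P} that the \emph{excess}
$$
E_\Omega(\mu)=N_\Omega(\mu)-\frac{|\Omega|}{4\pi}\,\mu
$$
is never negative. Tang \& Wang recently proved P\'olya's conjecture for bounded
simply connected planar domains, in the Dirichlet case \cite{TW} and, for
Lipschitz boundaries, in the Neumann case \cite{TWN}. Their result identifies
the leading term of the optimal value. The optimal shape, however, is decided by
the second term.

Without convexity, the two-term asymptotics are not uniform in the domain. A
competitor may have cracks, necks and resonating cavities of the size of the
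wavelength $\lambda^{-1/2}$ or smaller, and these change the second term itself.
For Neumann conditions there is also no domain monotonicity, and arbitrarily
many low eigenfunctions can live in an arbitrarily small region. We show that
among simply connected domains none of this helps.

\section{Main Results}

\subsection{The limit shape}
Our main result answers the question of Frank \& Larson for the Neumann
Laplacian on simply connected planar domains, for every positive order.

\begin{thm}\label{main}
Let $\gamma>0$, let $\lambda_n\to\infty$, and let $\Omega_n\subset\mathbb{R}^2$ be
arbitrary simply connected domains of area $1$. Then
$$
\liminf_{n\to\infty}\ \lambda_n^{-\gamma-1/2}
\left(R_\gamma(\Omega_n,\lambda_n)-\frac{\lambda_n^{\gamma+1}}{4\pi(\gamma+1)}\right)
\ \ge\ \frac{\Gamma(\gamma+1)}{4\,\Gamma(\gamma+3/2)},
$$
with equality for the disk. If the sequence on the left converges to the
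constant on the right, then $\Omega_n$ contains a disk of area $1-o(1)$.
\end{thm}

In particular, almost minimizers converge in measure, up to translations, to the
disk of area $1$.

\subsection{No boundary is better than a straight one}
Theorem \ref{main} follows from an inequality that holds in each range of
energies separately. A \emph{weight} is a function $0\le\varphi\in
C_c^\infty(0,\infty)$ with $\int\varphi(s)\sqrt s\,ds=1$. Given a weight and
$\lambda=\lambda_n$, we write
$$
[F]=\frac1{\sqrt\lambda}\int_0^\infty\varphi(s)F(s\lambda)\,ds .
$$
If $f$ is a Riemann map from the unit disk $\D$ onto a domain $G$, we set
$$
L(G)=\sup_{r<1}\int_0^{2\pi}|f'(re^{i\theta})|\,d\theta .
$$
This is the length of $\partial G$, with slits counted twice.

\begin{thm}\label{lower}
Let $\lambda_n\to\infty$ and let $\Omega_n$ be simply connected domains of area $1$
such that
\begin{equation}\label{hyp}
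\int_0^1E_{\Omega_n}(s\lambda_n)\,ds=\mathcal{O}(\sqrt{\lambda_n}).
\end{equation}
After passing to a subsequence, there are at most countably many simply
connected domains $G_i$ with $\sum_i|G_i|=1$, and points $a_n^i$, with the
following properties.
\begin{enumerate}
\item Given finitely many compact sets $K_i\subset G_i$, the sets $a_n^i+K_i$ are
disjoint subsets of $\Omega_n$ for large $n$.
\item For every weight,
$\displaystyle\liminf_{n\to\infty}\,[E_{\Omega_n}]\ge\frac1{4\pi}\sum_iL(G_i)$.
\end{enumerate}
\end{thm}

Equality holds in (2) when $\Omega_n$ is a fixed Lipschitz domain.

\subsection{P\'olya's inequality with a gain}
The sharp constant comes from an inequality at a single energy. Let $S$ be a
smooth Jordan domain whose positively oriented boundary runs from left to right
along a segment $I$ of the real axis. Let $T$ be a finite-dimensional space of
smooth functions supported in the interior of $I$, with the $L^2$ inner product.
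We define operators $X(z)$ and $V_k$ on $T$ by
$$
\langle X(z)f,f\rangle=\int_Iv_f\overline f\,dt,
\qquad
\langle V_kf,f\rangle=i\iint_{t'<t}J_0\big(k(t-t')\big)f(t')\overline{f(t)}\,dt'dt .
$$
Here $v_f$ solves $-\Delta v_f=zv_f$ in $S$ with $\partial_\nu v_f=f$ on
$\partial S$. Thus $X$ is a compression of the Neumann-to-Dirichlet map, while
$V_k$ does not depend on the rest of $S$. The operator $V_k$ is the compression
of the Fourier multiplier
\begin{equation}\label{symbol}
\frac{i}{\sqrt{k^2-\tau^2}}\quad(|\tau|<k),
\qquad
\frac{\operatorname{sgn}\tau}{\sqrt{\tau^2-k^2}}\quad(|\tau|>k).
\end{equation}
Since $\widehat f$ is analytic for $f\in T$, the operator
$\Im V_k=(V_k-V_k^*)/2i$ is positive definite.

\begin{thm}\label{gain}
If $k>0$ and $k^2$ is not a Neumann eigenvalue of $S$, then
$$
E_S(k^2)\ \ge\ \frac1\pi\tr\arccot\Big((\Im V_k)^{-1/2}\big(X(k^2)-\Re V_k\big)(\Im V_k)^{-1/2}\Big),
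$$
where $\arccot$ takes its values in $(0,\pi)$.
\end{thm}

For $T=\{0\}$ this is P\'olya's inequality. The idea of reading the excess off the
eigenphases of a boundary monodromy comes from the recent work on P\'olya's
conjecture by Tang \& Wang \cite{TW,TWN} and Baur \cite{B}. Our proof uses
finite matrices and does not rely on their theorems.

\subsection{Open problems}
Our results fall short of the unrestricted problem in three ways.
\begin{enumerate}
\item We need $\gamma>0$. Do the maximizers of a single eigenvalue $\mu_k$ among
simply connected domains converge in measure to a disk?
\item We do not allow holes. Does Theorem \ref{main} hold for all planar open
sets? This would imply P\'olya's conjecture for the Neumann Laplacian on all of them.
\item Our proof is two-dimensional. Does the analogue of Theorem \ref{main} hold
in $\mathbb{R}^3$ for all $\gamma>0$?
\end{enumerate}

\subsection{Organization and Notation}
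We identify $\mathbb{R}^2$ with $\mathbb{C}$. We write $H$ for the Neumann
Laplacian, $D(u)=\int|\nabla u|^2$, and $n_-$ for the number of negative
eigenvalues of a Hermitian matrix. Inner products are linear in the first
argument. Subscripts on $\lesssim$ and $\mathcal{O}$ indicate what the constants
depend on. A piecewise smooth boundary has finitely many corners, all with
positive interior angle. \S\ref{tools} collects tools for smoothing and cutting
domains, and Theorem \ref{gain} is proved in \S\ref{secgain}. \S\ref{lemmas}
contains three lemmas that are combined in \S\ref{proofs} to prove Theorems
\ref{main} and \ref{lower}.

\section{Some Useful Tools}\label{tools}

\subsection{Known results}
Frank \& Larson \cite{FLlip} proved that every fixed bounded Lipschitz domain
satisfies, for $\gamma>0$,
\begin{equation}\label{FL}
R_\gamma(\Omega,\lambda)=\frac{|\Omega|\lambda^{\gamma+1}}{4\pi(\gamma+1)}
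+\frac{\Gamma(\gamma+1)\,|\partial\Omega|}{8\sqrt\pi\,\Gamma(\gamma+3/2)}\,\lambda^{\gamma+1/2}
+o(\lambda^{\gamma+1/2}).
\end{equation}
Taking $\gamma=1$ and integrating by parts gives $[E_\Omega]\to|\partial\Omega|/4\pi$.
We also use the following classical facts.
\begin{itemize}
\item If $L(G)<\infty$, then $L(G)^2\ge4\pi|G|$, with equality only for disks \cite{C}.
\item Neumann eigenvalues are continuous along convergent sequences of uniformly
Lipschitz domains \cite{Ch,H}. In particular, corners can be rounded off.
\item Split the Sobolev space $H^1(\mathbb{T};\mathbb{C}^d)$ as $H_+\oplus H_-$,
the nonnegative and the negative frequencies, and let $P_-$ project onto $H_-$.
If $g$ is a smooth loop of invertible matrices, then $P_-g:H_-\to H_-$ is
Fredholm, and its index is the winding number of $\det g$ \cite{GK}.
\end{itemize}
For Carath\'eodory's kernel theorem and the boundary behavior of conformal maps
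we refer to \cite{Po}.

\subsection{Smoothing the boundary}
The first lemma lets us work with smooth domains.

\begin{lemma}\label{smooth}
Let $f$ map $\D$ conformally onto a domain $\Omega$ of finite area, and let
$\Lambda,\varepsilon>0$. If $r$ is close enough to $1$, then
$N_{f(r\D)}(\mu)\le N_\Omega(\mu+\varepsilon)$ for all $\mu\le\Lambda$.
\end{lemma}

\begin{proof}
By monotonicity in $\mu$, it suffices to show that
$\liminf_{r\to1}\mu_j(f(r\D))\ge\mu_j(\Omega)$ for each $j$. Pulling back to $\D$
preserves $D$ and turns the area into $\rho=|f'|^2$. Let $0<\mu<\mu_j(\Omega)$. The
spectral subspace of $[0,\mu]$ is spanned by at most $j-1$ orthonormal
eigenfunctions $v_i$, with $v_1$ constant. Setting $\ell_i(u)=\langle u,v_i\rangle$, we have
\begin{equation}\label{poinc}
\int_\D|u|^2\rho\ \le\ \frac{D(u)}\mu+\sum_i|\ell_i(u)|^2
\qquad\text{for }u\in C^\infty(\overline\D).
\end{equation}
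Each $\ell_i$ is bounded on $H^1(\D)$. For $i>1$ this follows from the eigenvalue
equation. For $i=1$, subtract from $u$ its $\rho$-mean, apply \eqref{poinc}, and
restrict the left side to $|z|<1/2$.

Since $\rho$ is subharmonic, the density $r^2\rho(rz)$ of $f(r\D)$ is at most the
average of the rotations $\rho(e^{i\theta}z)$ against the Poisson kernel. The
rotated functionals converge to $\ell_i$ in norm as $\theta\to0$. Averaging the
rotated versions of \eqref{poinc} therefore gives
$\int|u|^2r^2\rho(rz)\le(1/\mu+o(1))D(u)$ on the common kernel of the $\ell_i$.
The min-max principle finishes the proof.
\end{proof}

\subsection{Cutting in the interior}
Cutting a domain enlarges the form domain and so increases the counting
function. Away from the boundary, the average increase is universal.

\begin{lemma}\label{inner}
Let $B\Subset Q$ be Lipschitz Jordan domains, and let $\Omega_n\supset Q$ be bounded
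Lipschitz domains. Then $\xi_n=N_B+N_{\Omega_n\setminus\overline B}-N_{\Omega_n}$
satisfies $[\xi_n]\to|\partial B|/2\pi$.
\end{lemma}

\begin{proof}
Let $g$ be an even Schwartz function with compactly supported Fourier transform.
By finite speed of propagation, the kernel of $g(\sqrt{H/\lambda})$ at $(x,x)$
depends only on the geometry within distance $\mathcal{O}(\lambda^{-1/2})$ of $x$.
For large $n$, the cut therefore changes the trace of this operator by the same
amount in $\Omega_n$ as in $Q$. This amount is $-\int_0^\infty g'(x)\xi_n(\lambda x^2)\,dx$.
Applying \eqref{FL} with $\gamma=1$ to the fixed domains $B$, $Q\setminus\overline B$
and $Q$, we get
$$
\frac1{\sqrt\lambda}\int_0^\infty xh(x)\,\xi_n(\lambda x^2)\,dx
\longrightarrow\frac{|\partial B|}{2\pi}\int_0^\infty x^2h(x)\,dx
$$
for every even Schwartz function $h$ with compactly supported Fourier transform.
Take $h(x)=h_0(x)\cos(tx)$ with $h_0>0$. Since $\xi_n\ge0$, L\'evy's continuity
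theorem gives weak convergence of the measures
$\lambda^{-1/2}xh_0(x)\xi_n(\lambda x^2)\,dx$, and the claim follows.
\end{proof}

\subsection{Cutting up to the boundary}
A cut that reaches a rough boundary is harder to control. We choose it at random
in conformal coordinates, where the roughness becomes an integrable density.

\begin{lemma}\label{cut}
Let $S$ be a bounded domain of area at most $1$ with piecewise smooth boundary,
possibly with slits. Suppose that $S$ is conformally equivalent to
$\mathcal{X}\times(0,1)$, where $\mathcal{X}$ is a line, a circle or an interval. Let
$J\subset\mathcal{X}$ be an interval of length $w\ge2$, at distance at least $1$ from
any endpoint of $\mathcal{X}$. For at least half of all $x_0\in J$, the set $S'$
obtained by cutting along $\{x_0\}\times(0,1)$ satisfies
$$
0\le[N_{S'}-N_S]\lesssim_\varphi\lambda^{-1/2}+w^{-1/2}.
$$
\end{lemma}

\begin{proof}
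Let $\rho$ be the area measure in the coordinates $(x,y)$, and let $l\ge1$. Let
$\mathcal{V}\subset H^1(S')$ consist of the functions whose traces on both sides of
the cut are orthogonal to $\cos(\pi jy)$ for $0\le j\le l$. This space has
codimension at most $2l+2$, and we give it the norm $\sqrt D$. Let
$\mathcal{V}_0\subset H^1(S)$ be the subspace on which both traces vanish.

The orthogonal complement of $\mathcal{V}_0$ in $\mathcal{V}$ has an orthonormal basis
of harmonic functions $g(x)\cos(\pi jy)$, two for each $j>l$. They satisfy
$|g(x)|\lesssim j^{-1/2}e^{-\pi j\dist(x,x_0)}$. Let $\tau(x_0)$ be the sum of
their squared norms in $L^2(\rho)$. Then
$$
\frac1w\int_J\tau(x_0)\,dx_0\lesssim\frac1w\sum_{j>l}\frac1{j^2}\le\frac1{wl},
$$
so $\tau(x_0)\lesssim1/(wl)$ for at least half of all $x_0$.

Let $\iota$ and $\iota_0$ embed $\mathcal{V}$ and $\mathcal{V}_0$ into $L^2(\rho)$. The
nonzero eigenvalues of $\iota\iota^*$ and $\iota_0\iota_0^*$ are the reciprocals of
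the min-max values on these spaces. The difference of the two operators is
nonnegative and has trace $\tau(x_0)$. Hence the two counting functions satisfy
$\int(N_{\mathcal{V}}-N_{\mathcal{V}_0})\,\mu^{-2}d\mu\le\tau(x_0)$. Since
$N_{\mathcal{V}_0}\le N_S$ and $N_{S'}\le N_{\mathcal{V}}+2l+2$, we obtain
$$
\int_0^\Lambda(N_{S'}-N_S)\,d\mu\lesssim l\Lambda+\frac{\Lambda^2}{wl}.
$$
Take $\Lambda=\lambda\max\operatorname{supp}\varphi$ and $l=\lceil\sqrt{\lambda/w}\,\rceil$.
\end{proof}

\section{Proof of Theorem \ref{gain}}\label{secgain}

Let $q(u)=D(u)-k^2\|u\|^2$. We first bound $q$ on polyanalytic functions by a
first order form on the boundary. We then count the negative directions of that
form with the Toeplitz index. Finally, we extract the Weyl term from its monodromy.

\subsection{A boundary form}
Let $m$ be large and let $a_j=\frac k2\sqrt{1-j/m}$. Define $M$ on
$\mathbb{C}^{m+1}$ by $(Mu)_j=a_ju_{j+1}$ for $0\le j<m$ and $(Mu)_m=0$. Consider
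$u=e^{\bar zM}F(z)$ with $F$ holomorphic, so that $\bar\partial u=Mu$. By Stokes'
theorem,
\begin{align*}
-i\oint_{\partial S}\langle du-Mu\,d\bar z+M^*u\,dz,u\rangle
&=2\int_S\bar\partial\langle\partial u+M^*u,u\rangle\\
&=2\int_S\left(|\partial u+M^*u|^2+|Mu|^2-|M^*u|^2\right).
\end{align*}
We have $(M^*u)_0=0$ and
$$
|Mu|^2-|M^*u|^2=-\frac{k^2}4|u_0|^2+\frac{k^2}{4m}\sum_{j\ge1}|u_j|^2 .
$$
The boundary integral is thus at least $\int_S(2|\partial u_0|^2-\frac{k^2}2|u_0|^2)$.
If we subtract
$$
-\frac i2\oint_{\partial S}\overline{u_0}\,du_0=\int_S\left(|\partial u_0|^2-|\bar\partial u_0|^2\right),
$$
then what remains is at least $q(u_0)/2$.

Let $z(t)$, $0\le t\le\ell$, parametrize $\partial S$ by arclength, starting at the
left end of $I$. Put $s=(u_0/\sqrt2,u_1,\dots,u_m)$, and let $\widetilde M$ be $M$
with $a_0$ replaced by $\sqrt2a_0$. We have shown that
\begin{equation}\label{form}
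q(u_0)\le2b(s),\qquad b(s)=\int_0^\ell\langle\mathcal{D}s,s\rangle\,dt,\qquad
\mathcal{D}=-i\Big(\frac d{dt}-\bar z'\widetilde M+z'\widetilde M^*\Big)+\omega(t).
\end{equation}
Here $\omega\ge0$ is any smooth scalar function. Let $\Phi(t)$ be the unitary matrix
solving $\mathcal{D}\Phi=0$ with $\Phi(0)=1$. We choose $\omega$ to vanish on $I$,
with $\int\omega\le m^{-3}$, so that $1$ is not an eigenvalue of $U=\Phi(\ell)$. Then
$$
U=e^{-i\Psi}\qquad\text{with}\qquad0<\Psi<2\pi,
$$
and $\mathcal{D}$ is invertible on periodic functions.

\subsection{Counting negative directions}
Identify $\partial S$ with $\mathbb{T}$ by a Riemann map, so that the angle
$\theta(t)$ runs from $0$ to $2\pi$. The loops
$$
g_+(t)=\operatorname{diag}(2^{-1/2},1,\dots,1)\,e^{\bar z(t)M}
\qquad\text{and}\qquad
g_-(t)=\Phi(t)\,e^{i\Psi\theta(t)/2\pi}
$$
are smooth. By density, \eqref{form} holds for all $s\in g_+H_+$. On the other hand,
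$$
b(g_-h)=\int_0^{2\pi}\Big\langle\Big(-i\frac d{d\theta}+\frac\Psi{2\pi}\Big)h,h\Big\rangle d\theta<0
\qquad\text{for }0\ne h\in H_- .
$$
The matrices $M$ and $\widetilde M$ have trace zero, so $\det(g_+^{-1}g_-)$ has
winding number $\tr\Psi/2\pi+\mathcal{O}(m^{-2})$.

Write $X=X(k^2)$. For $f\in T$, consider the forms
\begin{align*}
\mathcal{Q}(v,f)&=q(v)+2\Re\int_Iv\overline f+\langle Xf,f\rangle,\\
\mathcal{B}(s,f)&=2b(s)+2\sqrt2\Re\int_Is_0\overline f+\langle Xf,f\rangle .
\end{align*}
Since $\mathcal{Q}(v,f)=q(v+v_f)$, the form $\mathcal{Q}$ has exactly $N_S(k^2)$
negative directions. Let $e_0$ be the first basis vector, let
$s_f=-\mathcal{D}^{-1}(fe_0)/\sqrt2$, and define $Y$ on $T$ by
$\langle Yf,f\rangle=\int\langle\mathcal{D}^{-1}(fe_0),fe_0\rangle\,dt$. Then
$$
\mathcal{B}(g_-h+s_f,f)=2b(g_-h)+\langle(X-Y)f,f\rangle .
$$
This is negative definite on $H_-\oplus T_-$, where $T_-$ is the negative spectral
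subspace of $X-Y$. The operator
$$
H_-\oplus T_-\to H_-,\qquad(h,f)\mapsto P_-g_+^{-1}(g_-h+s_f),
$$
is Fredholm, and its index is the winding number above plus $\dim T_-$. On its
kernel we have $s=g_-h+s_f\in g_+H_+$, and \eqref{form} gives
$\mathcal{Q}(u_0,f)\le\mathcal{B}(s,f)$. Therefore
\begin{equation}\label{count}
N_S(k^2)\ge\frac{\tr\Psi}{2\pi}+n_-(X-Y)-\mathcal{O}(m^{-2}).
\end{equation}

Next we compute $Y$. Let $Af=\int_I\Phi(t)^*e_0f(t)\,dt$. The periodic solution of
$\mathcal{D}s=fe_0$ is
$$
s(t)=\Phi(t)\Big(i(1-U)^{-1}UAf+i\int_0^t\Phi^*e_0f\Big),
\qquad\text{and}\qquad i(1-U)^{-1}U=\frac{\cot(\Psi/2)-i}2 .
$$
Define $V^{(m)}$ like $V_k$, with $J_0(kt)$ replaced by
$\langle e^{t(\widetilde M-\widetilde M^*)}e_0,e_0\rangle$. Since $Y$ is Hermitian, we find
$$
Y=\Re V^{(m)}+\tfrac12A^*\cot(\Psi/2)A
\qquad\text{and}\qquad
Z:=\Im V^{(m)}=\tfrac12A^*A .
$$
As $m\to\infty$, the matrices $\widetilde M$ stay bounded and converge strongly on
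$\ell^2$. By the Bessel recursion, the limiting orbit of $e_0$ has the components
$J_0(kt)$ and $\sqrt2(-1)^jJ_j(kt)$ for $j\ge1$. Hence $V^{(m)}\to V_k$, and $Z$ is
invertible for large $m$.

Let $p=\dim T$ and
$$
X_m=Z^{-1/2}(X-\Re V^{(m)})Z^{-1/2},\qquad Y_m=Z^{-1/2}(Y-\Re V^{(m)})Z^{-1/2}.
$$
Then $Y_m$ is the compression of $\cot(\Psi/2)$ by the isometry $A(2Z)^{-1/2}$. Let
$\psi_1\ge\psi_2\ge\dots$ be the eigenvalues of $\Psi$. Two applications of the
min-max principle give
$$
\tr\arccot X_m-\pi n_-(X-Y)\le\tr\arccot Y_m\le\frac{\psi_1+\dots+\psi_p}2 .
$$
Together with \eqref{count}, this shows that
\begin{equation}\label{count2}
N_S(k^2)\ge\frac1{2\pi}\sum_{j>p}\psi_j+\frac1\pi\tr\arccot X_m-\mathcal{O}(m^{-2}).
\end{equation}

\subsection{The Weyl term}
Extend $M$ to sequences indexed by $-\infty<j\le m$, with the same formula for
$a_j$. The extension satisfies the canonical commutation relation
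$[M^*,M]=k^2/4m$. Consequently, the monodromy of $s'=(\bar z'M-z'M^*)s$ around
$\partial S$ is the scalar
$$
\exp\Big(\frac{k^2}{8m}\oint_{\partial S}(z\,d\bar z-\bar z\,dz)\Big)=e^{-i\psi},
\qquad\text{where}\qquad\psi=\frac{k^2|S|}{2m}.
$$
Let $v$ be a unit vector supported on the indices $j\ge j_0=\lceil\sqrt m\,\rceil$.
We compare the Dyson series of $e^{-i\psi}v$ with that of $e^{i\int\omega}Uv$. Both
generators are tridiagonal, and they agree on the positive indices, so the terms
of order less than $j_0$ coincide. In either series, the term of order $l$ has
norm at most $(k\ell)^l(1+l/m)^{l/2}/l!$. It follows that
$$
|Uv-e^{-i\psi}v|=\mathcal{O}_{k,S}(m^{-2}).
$$
Thus at least $m+1-j_0$ eigenvalues of $\Psi$ equal $\psi+\mathcal{O}_{k,S}(m^{-2})$.
All the others are positive, so
$$
\sum_{j>p}\psi_j\ge(m+1-j_0-p)\big(\psi-\mathcal{O}_{k,S}(m^{-2})\big)\longrightarrow\frac{k^2|S|}2 .
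$$
Letting $m\to\infty$ in \eqref{count2} proves Theorem \ref{gain}. \qed

\medskip
By Lemma \ref{smooth}, it follows that $E_\Omega\ge0$ for every simply connected
domain of finite area. We use this from now on without comment.

\section{Lemmas for the Proof of Theorems \ref{main} and \ref{lower}}\label{lemmas}

\subsection{A straight side counts twice}
A straight side $I$ contributes $|I|/4\pi$ to the second Weyl term. We show that
the rest of the boundary, however rough, contributes at least as much.

\begin{lemma}\label{side}
Let $S_n$ be piecewise smooth Jordan domains that contain a fixed open rectangle,
one of whose sides $I$ lies on $\partial S_n$. Then
$\liminf\,[E_{S_n}]\ge|I|/2\pi$ for every weight.
\end{lemma}

\begin{proof}
After shortening $I$ slightly and rounding the corners, we may assume that $S_n$ is
smooth and placed as in Theorem \ref{gain}. Fix $s>0$, $0<\delta<1$ and $l<|I|$,
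and let $k^2=s\lambda$. Choose a real smooth function $\chi$, supported in the
interior of $I$, with $\sum_j\chi(t+jl)^2=1$. Let $T$ be spanned by the
orthonormal functions
$$
l^{-1/2}\chi(t)e^{2\pi ijt/l}\qquad\text{with}\qquad|2\pi j/l|\le(1-\delta)k .
$$
Its dimension is $p=(1-\delta)kl/\pi+\mathcal{O}(1)$. For unit vectors $f\in T$, the
transform $\widehat f(\tau)$ decays faster than any power of $|\tau|$ on
$|\tau|\ge(1-\delta/2)k$, uniformly in $k$. Let $Z_0$ be the compression to $T$ of the
multiplier $(k^2-\tau^2)^{-1/2}$, cut off to $|\tau|<(1-\delta/2)k$. Then
$Z_0\ge1/(2k)$ for large $k$.

Let $\varepsilon>0$ be small compared with $\delta$. By \eqref{symbol}, we have for large $n$
\begin{equation}\label{Vapprox}
V_{\sqrt\mu}=iZ_0+\mathcal{O}_\delta(\sqrt\varepsilon/k)
\qquad\text{whenever}\qquad|\mu-k^2|\le\sqrt\varepsilon\,k^2 .
\end{equation}
At the complex energy $z_0=k^2(1+i\varepsilon)$, we claim that also
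\begin{equation}\label{Xapprox}
X(z_0)=iZ_0+\mathcal{O}_\delta(\varepsilon/k).
\end{equation}
Indeed, the half-plane solution with Neumann data $f\in T$ is a single layer
potential. It is exponentially small in $k$, together with its gradient, at a
fixed distance from $\operatorname{supp}\chi$. After a cutoff near the other three
sides of the rectangle, it solves the problem on $S_n$ up to an exponentially
small functional on $H^1(S_n)$. The resolvent at $z_0$ is polynomially bounded in
$k$ from the dual of $H^1(S_n)$ to $H^1(S_n)$, uniformly in the domain. Up to a
negligible error, $X(z_0)$ is therefore the compression of the half-plane
multiplier $(\tau^2-z_0)^{-1/2}$. This gives \eqref{Xapprox}.

Since $\Im X(z)\ge0$ in the upper half-plane, the function
$$
h(z)=\Im\tr\log\big(Z_0^{-1/2}X(z)Z_0^{-1/2}+i\big)
$$
is harmonic there, with values in $[0,\pi p]$. By \eqref{Xapprox}, we have
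$h(z_0)=\pi p/2+\mathcal{O}_\delta(\varepsilon p)$. On the real axis,
$h(\mu)=\tr\arccot(Z_0^{-1/2}X(\mu)Z_0^{-1/2})$.

In the window of \eqref{Vapprox}, the eigenvalues $x$ of this last matrix and those
of the matrix in Theorem \ref{gain} differ by
$\mathcal{O}_\delta(\sqrt\varepsilon)(1+|x|)$, by the min-max principle. Their
arccotangents differ by $\mathcal{O}_\delta(\sqrt\varepsilon)$, and so
$$
E_{S_n}(\mu)\ge h(\mu)/\pi-\mathcal{O}_\delta(\sqrt\varepsilon\,p)
$$
almost everywhere in the window. Seen from $z_0$, the complement of the window has
harmonic measure $\mathcal{O}(\sqrt\varepsilon)$. Poisson's formula now yields
$$
\liminf_{n\to\infty}\frac1{\sqrt\lambda}\int_{|t|\le\sqrt\varepsilon}
E_{S_n}\big(s\lambda(1+t)\big)\frac{\varepsilon\,dt}{\pi(t^2+\varepsilon^2)}
\ \ge\ \big(1-\mathcal{O}_\delta(\sqrt\varepsilon)\big)\frac{(1-\delta)l\sqrt s}{2\pi}.
$$
We integrate this in $s$ against
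$(1-\sqrt\varepsilon)\min_{|t|\le\sqrt\varepsilon}\varphi(s(1+t))$. By Fatou's lemma
and $E_{S_n}\ge0$, the left side becomes at most $\liminf\,[E_{S_n}]$. Finally, let
$\varepsilon\to0$, $\delta\to0$ and $l\to|I|$.
\end{proof}

\subsection{Little area lies near the boundary}
Kr\"oger \cite{K} tested the Neumann Laplacian with plane waves. To detect cracks as
well, we multiply the plane waves by square roots that branch at boundary points.
These are single-valued because the domain is simply connected.

\begin{lemma}\label{thin}
Let $\Omega_n$ be smooth Jordan domains of area at most $1$ that satisfy
\eqref{hyp}. There is a constant $C$ such that, for all $0<\delta<1$,
$$
\limsup_{n\to\infty}\big|\{x\in\Omega_n:\dist(x,\partial\Omega_n)<\delta\}\big|\le C\delta .
$$
\end{lemma}

\begin{proof}
Write $\Omega=\Omega_n$ and $k=\sqrt\lambda$. Let $g\in H^1(\Omega)$, extended by zero,
satisfy
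\begin{equation}\label{gcond}
|g|\le1\qquad\text{and}\qquad\int_\Omega\left(|\nabla g|^2+k^2(1-|g|^2)\right)\le k .
\end{equation}
We first show that
\begin{equation}\label{osc}
\int_{\mathbb{R}^2}O_g\lesssim\frac1k,\qquad\text{where}\qquad
O_g(x)=k^2\int_{|h|\le1/k}|g(x+h)-g(x)|^2\,dh .
\end{equation}
The function $F(s)=(1-s)_+$ satisfies
$$
(F(s)-F(t))^2\le F(s)^2-F(t)^2+2F(t)(s-t).
$$
Set $t=|\xi|^2/\lambda$. Integrate in $s$ against the spectral measure of $H/\lambda$ for
the vector $ge^{i\xi\cdot x}$, and then integrate against $d\xi/4\pi^2$. The term that
is odd in $\xi$ drops out, and Plancherel's theorem gives
$$
\big\|F(H/\lambda)g-gF(-\Delta/\lambda)\big\|_{\rm HS}^2
\le2\int_0^1(1-s)E_\Omega(s\lambda)\,ds+\mathcal{O}(k)\lesssim k .
$$
Here $\Delta$ is the Laplacian of the plane, and the operators map $L^2(\mathbb{R}^2)$
to $L^2(\Omega)$. The same bound holds with $g$ replaced by $1_\Omega$. Let $K(x-y)$ be
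the kernel of $F(-\Delta/\lambda)$. Eliminating $F(H/\lambda)$ between the two bounds
gives
$$
\iint|K(x-y)|^2\,|g(x)-g(y)|^2\,dx\,dy\lesssim k .
$$
Since $K(h)\gtrsim k^2$ for $|h|\le1/k$, this proves \eqref{osc}.

Apply \eqref{osc} to $g=1_\Omega$. The function $h\mapsto|\Omega\triangle(\Omega+h)|$ is
subadditive, so it is $\mathcal{O}(\delta)$ for $|h|\le\delta$. Hence the points
$x\in\Omega$ for which $\Omega$ fills less than half of the disk $B(x,\delta)$ have
total area $\mathcal{O}(\delta)$.

Among the remaining points within distance $\delta$ of the boundary, choose a maximal
$\delta$-separated set. It has $\mathcal{O}(\delta^{-2})$ elements and splits into
$\mathcal{O}(1)$ classes that are $10\delta$-separated. Fix one class and move each of
its points by at most $\delta$ to a point $a_i\in\partial\Omega$. It suffices to show
that $\sum_i|\Omega\cap B(a_i,2\delta)|\lesssim\delta$. Using continuous branches on
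$\Omega$, define
$$
g(z)=\prod_i\min(1,k|z-a_i|)\,\Big(\frac{z-a_i}{|z-a_i|}\Big)^{1/2}.
$$
The integral in \eqref{gcond} is $\mathcal{O}_\delta(\log k)$, so \eqref{osc} applies for
large $n$.

Let $x_0\in\Omega$ with $1/k<|x_0-a_i|<2\delta$. Let $x_1,\dots,x_l=x_0$ be its
successive rotations about $a_i$ by the angle $2\pi/l$, where
$l=\lceil8\pi\delta k\rceil$. Consecutive points are at most $1/(2k)$ apart. We claim
that $|g(x_{j+1})-g(x_j)|\ge1$ for some $j$. This is clear if some $x_j$ lies outside
$\Omega$. Otherwise, the argument of $g^2$ increases by $2\pi$ around the circle, in
steps of size $\mathcal{O}_\delta(1/k)$, and so $g$ must jump by a sign at some step.

For such $j$ we have $O_g(x_j)+O_g(x_{j+1})\gtrsim1$. Integrating over $x_0$ and
summing over $i$ gives
\[
\sum_i|\Omega\cap B(a_i,2\delta)|\lesssim l\int O_g+\mathcal{O}_\delta(k^{-2})\lesssim\delta .\qedhere
\]
\end{proof}

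\subsection{Inscribing segments}
We approximate a domain from inside by a curve that consists mostly of straight
segments and comes very close to the boundary between them.

\begin{lemma}\label{segments}
Let $f:\D\to G$ be a Riemann map with $L(G)<\infty$, and let $\varepsilon>0$. There are
$p\ge2$ and $a>0$ such that, for every $r$ close to $1$, there is a Lipschitz Jordan
domain $B$ with piecewise analytic boundary, $f(0)\in B\subset f(r\D)$, and the
following properties.
\begin{enumerate}
\item The curve $\partial B$ contains disjoint straight segments $I_1,\dots,I_p$ of total
length at least $L(G)-\varepsilon$. The rest of $\partial B$ has length at most $\varepsilon$.
\item Between any two consecutive segments, $\partial B$ contains the image of an arc of
$|w|=r$ of angle at least $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F(\zeta)=f(e^{i\zeta})$ for $\Im\zeta>0$. Since $f'$ belongs to the Hardy space,
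$F'$ has nonzero nontangential limits almost everywhere, and
$\int_0^{2\pi}|F'|=L(G)$. Moreover, $F^*(x)=\sup_y|F'(x+iy)|$ is integrable.

Fix a small $\eta>0$. Let $x_0$ be a point with such a limit that is also a Lebesgue
point of $|F'|$ and of $F^*$. As $l\to0$,
$$
i+\frac{F(x_0+l\zeta)-F(x_0+il)}{lF'(x_0)}\longrightarrow\zeta
$$
locally uniformly in the upper half-plane. For small $l$, there is thus an analytic
graph over $J=[x_0-l,x_0+l]$, with heights between $\eta l/2$ and $2\eta l$, that $F$
maps to a straight segment. This segment has length at least $(1-\eta)\int_J|F'|$.

There are arbitrarily small $l$ with $F^*(x_0-l)+F^*(x_0+l)\le4F^*(x_0)$. For these,
the two vertical segments below the ends of the graph have images of total length
at most $8\eta\int_JF^*$. By Vitali's covering theorem, we can choose $p\ge2$ disjoint
such intervals in $\mathbb{R}/2\pi\mathbb{Z}$ so that the integral of $F^*$ over their
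complement is at most $\eta$.

Follow the graphs over these intervals, follow the line $\Im\zeta=\log(1/r)$
elsewhere, and join the pieces by vertical segments. For small $\eta$, the image of
this curve bounds the required domain.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{lower}}\label{proofs}

\subsection{A single limit domain}
We begin with the contribution of one limit domain, which contains the main argument.

\begin{proposition}\label{single}
Let $\Omega_n$ be piecewise smooth Jordan domains of area at most $1$. Suppose that
Riemann maps $f_n:\D\to\Omega_n$ converge locally uniformly to a Riemann map
$f:\D\to G$ with $L(G)<\infty$. Then $\liminf\,[E_{\Omega_n}]\ge L(G)/4\pi$ for every
weight.
\end{proposition}

\begin{proof}
We may pass to subsequences freely. Take $B$ from Lemma \ref{segments}. For large
$n$, the set $A_n=\Omega_n\setminus\overline B$ is an annulus. Let $u_n$ be harmonic in
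$A_n$, equal to $0$ on $\partial B$ and to $1$ on $\partial\Omega_n$. Together with its
conjugate, $u_n$ maps $A_n$ conformally onto a cylinder of height $1$. An arc of
$\partial B$ goes to an arc whose length is the flux of $\nabla u_n$ through it.

Along a subsequence, $u_n$ converges locally uniformly to a harmonic function $u$ on
$G\setminus\overline B$. By reflection, the convergence is smooth up to the analytic
arcs of $\partial B$. For $r<r'<1$ and large $n$, the maximum principle gives
$u_n\ge1-\log|f_n^{-1}|/\log r'$, and hence
$$
u\ge1-\frac{\log|f^{-1}|}{\log r}.
$$
Both sides vanish on the $p$ arcs in Lemma \ref{segments}(2). For large $n$, each of
these arcs therefore has length at least $w=a/(2\log(1/r))$ on the cylinder.

Apply Lemma \ref{cut} to the middle third of each arc in turn. This cuts $A_n$ into
piecewise smooth Jordan domains $S_n^1,\dots,S_n^p$ with $I_j\subset\partial S_n^j$, and
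it raises the counting function by $\xi_n'$, where
$$
\limsup_{n\to\infty}\,[\xi_n']\lesssim_\varphi p\,w^{-1/2}.
$$
The normal derivative of $u$ is positive in the interior of $I_j$. The cuts thus stay
at a fixed distance from any compact subsegment of that interior, and $S_n^j$ contains
a fixed rectangle on this subsegment. Lemma \ref{side} gives
$\liminf\,[E_{S_n^j}]\ge|I_j|/2\pi$.

With $\xi_n$ as in Lemma \ref{inner}, we have
$$
E_{\Omega_n}=E_B+\sum_jE_{S_n^j}-\xi_n-\xi_n' .
$$
Therefore
\begin{align*}
\liminf_{n\to\infty}\,[E_{\Omega_n}]
&\ge\frac{|\partial B|}{4\pi}+\sum_j\frac{|I_j|}{2\pi}-\frac{|\partial B|}{2\pi}
-\mathcal{O}_\varphi(p\,w^{-1/2})\\
&\ge\frac{L(G)-2\varepsilon}{4\pi}-\mathcal{O}_\varphi(p\,w^{-1/2}).
\end{align*}
Let $r\to1$, so that $w\to\infty$ while $p$ stays fixed, and then let $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}
\begin{proof}
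By Lemma \ref{smooth}, there are smooth Jordan domains $\Omega_n'\subset\Omega_n$ of
area at least $1-\lambda_n^{-2}$ such that
$E_{\Omega_n'}(\mu)\le E_{\Omega_n}(\mu+1)+1$ for $\mu\le\lambda_n^2$. They satisfy
\eqref{hyp} with $\lambda_n/2$ in place of $\lambda_n$, so Lemma \ref{thin} applies to
them. It suffices to prove (1) and (2) for these domains, and we drop the prime.

\emph{The limit domains.} For each $\delta=1/l$, choose a maximal
$\delta/2$-separated subset of
$$
\{x\in\Omega_n:\dist(x,\partial\Omega_n)\ge\delta\}.
$$
It has $\mathcal{O}(\delta^{-2})$ points. By a diagonal argument, we may assume that
its size is eventually constant. We may also assume that the hyperbolic distance in
$\Omega_n$ between any two of the chosen sequences of points is bounded or tends to
infinity. Being at bounded distance is an equivalence relation, and we pick one
sequence $a_n^i$ from each class.

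Let $f_n^i:\D\to\Omega_n-a_n^i$ be the Riemann map with $f_n^i(0)=0$ and positive
derivative at $0$. The areas are bounded above and these derivatives are bounded
below. Along a subsequence, $f_n^i$ therefore converges to a Riemann map
$f^i:\D\to G_i$. For fixed $r<1$, any two of the sets $a_n^i+f_n^i(r\D)$ are eventually
disjoint. This gives (1) and $\sum|G_i|\le1$. For each $\delta$, finitely many of these
sets, with $r$ close to $1$, cover all points at distance at least $\delta$ from the
boundary. By Lemma \ref{thin}, it follows that $\sum|G_i|=1$.

\emph{Finite length.} Let $G=G_i$. By the kernel theorem, each point of $\partial G$ is a
limit of boundary points of $\Omega_n-a_n^i$. Lemma \ref{thin} and Fatou's lemma give
$$
|\{x\in G:\dist(x,\partial G)<\delta\}|\le C\delta .
$$
Apply the coarea formula and Sard's theorem to a mollification of
$\dist(\,\cdot\,,\mathbb{R}^2\setminus G)$. We find that every compact connected subset
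of $G$ is surrounded by a smooth Jordan curve in $G$ of length $\mathcal{O}(C)$. The
interior of this curve lies in $G$. The Riemann maps of such interiors converge to
$f^i$, and hence $L(G)<\infty$.

\emph{Separating the limits.} Fix $m$. We cut $\Omega_n$ into $m$ Jordan domains, each
containing one of the points $a_n^1,\dots,a_n^m$. Suppose that a piece contains two of
them. Their hyperbolic distance in that piece tends to infinity. We can therefore map
the piece onto $\mathbb{R}\times(0,1)$ so that these two points go to $(0,1/2)$ and
$(w_n,1/2)$, with $w_n\to\infty$.

There is an interval in $(0,w_n)$ of length $w_n/(3m)$ whose distance to the abscissas
of all marked points in the piece is at least $w_n/(3m)$. Cut there by Lemma \ref{cut},
avoiding existing corners. The increase $\xi$ of the counting function satisfies
$[\xi]\to0$. Around each of its marked points, a new piece contains a hyperbolic disk
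of the old piece whose radius tends to infinity. By the Schwarz lemma, the limits of
the Riemann maps are unchanged.

After $m-1$ cuts, we apply Proposition \ref{single} to a translate of each piece. This
gives $\liminf\,[E_{\Omega_n}]\ge\sum_{i\le m}L(G_i)/4\pi$. Since $m$ is arbitrary,
(2) follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Let $e_n$ denote the quantity under the lower limit, and let $c_\gamma$ be the constant
on the right. Then
$$
e_n=\frac\gamma{\sqrt{\lambda_n}}\int_0^1(1-s)^{\gamma-1}E_{\Omega_n}(s\lambda_n)\,ds .
$$
Consider any subsequence along which $e_n$ has a finite limit. Since
$E_{\Omega_n}\ge0$, condition \eqref{hyp} holds with $\lambda_n/2$ in place of
$\lambda_n$. The conclusion of Theorem \ref{lower} is unaffected by this rescaling.

Approximate $\gamma(1-s)^{\gamma-1}$ on $(0,1)$ from below by multiples of weights, and
note that $\int_0^1\gamma(1-s)^{\gamma-1}\sqrt s\,ds=2\sqrt\pi\,c_\gamma$. Theorem
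\ref{lower} and the isoperimetric inequality give
$$
\lim_{n\to\infty}e_n\ \ge\ c_\gamma\sum_i\frac{L(G_i)}{2\sqrt\pi}
\ \ge\ c_\gamma\sum_i\sqrt{|G_i|}\ \ge\ c_\gamma .
$$
By \eqref{FL}, the disk attains $c_\gamma$.

If $e_n\to c_\gamma$, then all these inequalities are equalities. There is thus only one
limit domain, and it is a disk of area $1$. By Theorem \ref{lower}(1), a translate of
any smaller disk eventually lies in $\Omega_n$. Every subsequence has a further
subsequence with this property, which proves the last claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} P.~R.~S.~Antunes and P.~Freitas.
Optimal spectral rectangles and lattice ellipses.
{\em Proc. Roy. Soc. London Ser. A}, 469(2150), 2013.

\bibitem{B} M.~Baur.
Exact Weyl formula for rectifiable Jordan domains. arXiv:2612.01944, 2026.

\bibitem{BBG} M.~van den Berg, D.~Bucur, and K.~Gittins.
Maximising Neumann eigenvalues on rectangles.
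{\em Bull. Lond. Math. Soc.}, 48(5):877--894, 2016.

\bibitem{C} T.~Carleman.
Zur Theorie der Minimalfl\"achen. {\em Math. Z.}, 9:154--160, 1921.

\bibitem{Ch} D.~Chenais.
On the existence of a solution in a domain identification problem.
{\em J. Math. Anal. Appl.}, 52:189--219, 1975.

\bibitem{FLlip} R.~L.~Frank and S.~Larson.
Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains.
{\em Invent. Math.}, 2025. arXiv:2407.11808.

\bibitem{FLconvex} R.~L.~Frank and S.~Larson.
Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains.
{\em Comm. Pure Appl. Math.}, 2026. arXiv:2410.04769.

\bibitem{FLsurvey} R.~L.~Frank and S.~Larson.
An asymptotic shape optimization problem for Riesz means of Laplacian eigenvalues.
arXiv:2604.18262, 2026.

\bibitem{GK} I.~C.~Gohberg and M.~G.~Krein.
Systems of integral equations on a half line with kernels depending on the
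difference of arguments. {\em Amer. Math. Soc. Transl. (2)}, 14:217--287, 1960.

\bibitem{H} A.~Henrot.
{\em Extremum problems for eigenvalues of elliptic operators.} Birkh\"auser, 2006.

\bibitem{K} P.~Kr\"oger.
Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space.
{\em J. Funct. Anal.}, 106:353--357, 1992.

\bibitem{L} S.~Larson.
Asymptotic shape optimization for Riesz means of the Dirichlet Laplacian over convex
domains. {\em J. Spectr. Theory}, 9:857--895, 2019.

\bibitem{MS} N.~F.~Marshall and S.~Steinerberger.
Triangles capturing many lattice points. {\em Mathematika}, 64:551--582, 2018.

\bibitem{P} G.~P\'olya.
On the eigenvalues of vibrating membranes.
{\em Proc. London Math. Soc. (3)}, 11:419--433, 1961.

\bibitem{Po} Ch.~Pommerenke.
{\em Boundary behaviour of conformal maps.} Springer, 1992.

\bibitem{TW} Q.~Tang and Z.~Wang.
Strict Dirichlet P\'olya inequality for simply connected planar domains.
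arXiv:2610.13139, 2026.

\bibitem{TWN} Q.~Tang and Z.~Wang.
Preprint on the strict Neumann P\'olya inequality for simply connected Lipschitz
domains, 2026; as quoted in arXiv:2612.30032.

\end{thebibliography}
\end{document}
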